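\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\corr}{corr}

\title{Expanding Grassmann posets of bounded degree\\ and quasipolynomial size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subposet of the Grassmann poset can be sparse in two senses: each point can lie in few faces, and the points can be few compared with the space they span. We construct high-dimensional expanders that are sparse in both senses at once. For every $q,d,\gamma$ and all large $n$, we obtain a $d$-dimensional $\gamma$-two-sided link expander that spans $\F_q^n$, has $O(1)$ faces through each point, and has $\exp(O(\log^{d+1}n))$ faces in total.

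This proves a conjecture of Dikstein, Dinur, Filmus and Harsha, with an additional bound on the size. It also gives Cayley high-dimensional expanders over $\F_2^n$, in every dimension, with quasipolynomial degree and $O(1)$ faces through each edge. Above dimension two, the best earlier degree was $\exp(n^{\eps})$, with unboundedly many faces through each edge. Finally, we show that the Blum--Luby--Rubinfeld test is sound on these posets, so that they serve as a sparse model of the Hadamard code.
\end{abstract}

\section{Introduction}

Bounded-degree high-dimensional expanders~\cite{LSV,KO} imitate the complete simplicial complex using only linearly many faces. Dikstein, Dinur, Filmus and Harsha~\cite{DDFH} showed that they support a form of Fourier analysis. Their theory applies to all \emph{expanding posets} (eposets). Its other main example is the Grassmann poset of subspaces of $\F_q^n$, which underlies linearity testing, low-degree testing and the 2-to-2 games theorem~\cite{KMS}. They conjectured that the Grassmann poset also has bounded-degree subposets with arbitrarily good expansion.

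The Grassmann poset is used to encode linear functions. A sparse model of it should therefore also carry many linear functions, that is, it should span a space of large dimension. We construct models that meet both requirements.

\subsection{Two notions of sparsity}

\emph{Few faces through each point.} Kaufman and Tessler~\cite{KT} constructed bounded-degree subposets whose links have second eigenvalue at most $\frac{q-1}{q}+o(1)$. This value is a fixed point of their trickling-down theorem, so that theorem does not improve it. The conjecture asks for an arbitrarily small value.

\emph{Few points in a large space.} Golowich~\cite{Gol} obtained arbitrarily good expansion with $\exp(O(\sqrt n))$ points spanning $\F_2^n$. He showed that such posets generate Cayley high-dimensional expanders over $\F_2^n$, whose degree is the number of points. Dikstein, Liu and Wigderson~\cite{DLW} reduced this number to $\exp(n^\eps)$ for every $\eps>0$, and asked whether it can be polynomial. Mao~\cite{Mao} achieved polynomial size for posets of points and lines, that is, for two-dimensional Cayley complexes, with $O(\log n)$ lines through each point. None of these constructions has bounded degree.

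\subsection{A poset that is sparse in both senses}

The terms in the following statement are defined in Section~\ref{sec:setup}.

\begin{theorem}[Main theorem]\label{thm:main}
For every prime power $q$, every $d\ge1$ and every $\gamma>0$ there is a constant $C$ with the following property. For all $n\ge C$ there is a $d$-dimensional Grassmann complex $X$ in $\F_q^n$ such that:
\begin{enumerate}
\item $X$ is a $\gamma$-two-sided link expander.
\item Every point of $X$ lies in at most $C$ faces.
\item The points of $X$ span $\F_q^n$.
\item $X$ has at most $\exp(C\log^{d+1}n)$ faces.
\end{enumerate}
\end{theorem}

The first two items give the conjecture of~\cite{DDFH}. Indeed, $|X(d)|=O(|X(0)|)$, and $X$ is a $\gamma$-eposet with the parameters of the Grassmann poset, by~\eqref{eq:eposet} below. Through Golowich's correspondence we also obtain simplicial complexes.

\begin{corollary}[Cayley complexes]\label{cor:cayley}
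For every $D\ge2$, every $\gamma>0$ and all large $n$, there is a weighted translation-invariant $D$-dimensional simplicial complex on $\F_2^n$ that is a $\gamma$-two-sided link expander, has degree $\exp(O(\log^Dn))$, and has $O(1)$ faces through each edge.
\end{corollary}

We do not reach polynomial size. That question of~\cite{DLW} is not settled here for $D\ge3$, and for $D=2$ the degree in~\cite{Mao} is smaller than ours. Our constants are very large, and we have not tried to optimize them.

\subsection{A linearity test}

The following theorem shows that a classical property of the Hadamard code survives in the sparse model. Over $\F_2$ we identify a point with its nonzero vector.

\begin{theorem}[BLR test on Grassmann complexes]\label{thm:blr}
Let $X$ be a Grassmann complex over $\F_2$ of dimension at least $3$ that is a $\frac1{200}$-two-sided link expander. Suppose that $f\colon X(0)\to\F_2$ is nonlinear on a random face of $X(1)$ with probability $\eps$. Then there is a function $g$, linear on every face of $X$, with $\Pr_{\Pi_0}[f\ne g]=O(\eps)$. The implied constant is absolute.
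\end{theorem}

The proof combines the self-correction of~\cite{BLR} with iterated local correction, as in~\cite{DDHR}. See~\cite{KP} for related testing results on sparse posets.

\subsection{Overview of the construction}

We use cosets in a unipotent group, as do Kaufman and Oppenheim~\cite{KO}. The top faces come from the translates of one $k$-dimensional subspace $x(T)$ in a representation of a group $G$. Each generator of $G$ fixes a hyperplane of $x(T)$ pointwise. There are three ingredients.

The first gives a large span. Let $c=k-1$ be even, and let $Z\supset T$ have dimension $\Theta(m)$. Consider the vectors $u\wedge\exp(v)$ in the exterior algebra of $Z$, where $u\in Z$ and $v\in\Lambda^cZ$. They have $O(m^c)$ parameters, yet they span $2^{\Omega(m)}$ dimensions. Adding to $v$ the volume form of a hyperplane $H\subset T$ changes none of the vectors with $u\in H$. This is related to Mao's use of minors, which are affine under rank-one updates~\cite{Mao}.

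These vectors have unbounded stabilizers, so they do not give bounded degree. The second ingredient is another representation of the same group in which the stabilizers are bounded. It is built from a periodic Koszul complex and a second, bounded, exterior algebra.

After this, a bounded number of cosets can still yield the same subspace, which would disconnect the links. The third ingredient separates them. It attaches a bounded number of random linear maps, whose kernels record a coloring of the cosets.

\subsection*{Paper organization}
Section~\ref{sec:setup} contains the definitions. Section~\ref{sec:realize} turns a group with suitable properties into a Grassmann complex. Section~\ref{sec:mixing} proves a mixing lemma for unipotent groups, and Section~\ref{sec:group} constructs the group. Theorem~\ref{thm:main} and Corollary~\ref{cor:cayley} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:blr} in Section~\ref{sec:blr}.

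\section{Basic setup}\label{sec:setup}

A \emph{$d$-dimensional Grassmann complex} $X$ over $\F_q$ is given by a distribution $\Pi_d$ on the $(d+1)$-dimensional subspaces of a finite $\F_q$-vector space. Its \emph{faces} are all subspaces of the members of the support. The set of faces of linear dimension $i+1$ is $X(i)$, and the members of $X(0)$ are \emph{points}. We sample from $\Pi_i$ by taking a uniformly random hyperplane of a sample from $\Pi_{i+1}$.

Let $s\in X(i)$ with $-1\le i\le d-2$. A random edge of the \emph{link graph} of $s$ is obtained by drawing $t\sim\Pi_{i+2}$ conditioned on $t\supset s$, and then two distinct uniformly random faces strictly between $s$ and $t$. We call $X$ a \emph{$\gamma$-two-sided link expander} if the random walk on every link graph has norm at most $\gamma$ on functions of mean zero.

Two distinct hyperplanes of a face meet in codimension two. So the quadratic form of the non-lazy upper walk on $X(i)$ is the average of the quadratic forms of the link graphs of $X(i-1)$. As in~\cite{DDFH}, it follows that the Up and Down operators of a $\gamma$-two-sided link expander satisfy
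\begin{equation}\label{eq:eposet}
\|D_{i+1}U_i-r_iI-(1-r_i)U_{i-1}D_i\|\le\gamma,\qquad r_i=\frac{q-1}{q^{i+2}-1},\quad 0\le i<d.
\end{equation}
This is the eposet condition.\footnote{The conjecture in~\cite{DDFH} is printed with numerator $1$ in $r_i$, which agrees with ours for $q=2$. For general $q$, the laziness of the upper walk has numerator $q-1$, as elsewhere in~\cite{DDFH}.}

For random variables $A,B$, the \emph{maximal correlation} $\corr(A,B)$ is the least $\rho\ge 0$ such that $|\E f(A)h(B)|\le\rho\|f\|\|h\|$ for all $f,h$ of mean zero. A \emph{random frame} $(x_0,\dots,x_d)$ of $X$ is a uniformly random ordered basis of a sample from $\Pi_d$.

\begin{lemma}\label{lem:frames}
$X$ is a $\gamma$-two-sided link expander if and only if, for every $0\le j<d$, we have $\corr(x_j,x_{j+1})\le\gamma$ conditioned on any value of $(x_0,\dots,x_{j-1})$.
\end{lemma}
\begin{proof}
Let $s$ be the span of $x_0,\dots,x_{j-1}$. The pair $(s+\ip{x_j},s+\ip{x_{j+1}})$ is a random edge $(a,b)$ of the link graph of $s$. Given this edge, $x_j$ and $x_{j+1}$ are independent and uniform in $a\setminus s$ and $b\setminus s$. Hence $\corr(x_j,x_{j+1})=\corr(a,b)$, which is the norm in question.
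\end{proof}

From now on $F$ is a finite field, $K$ is a finite extension of $F$, and $T=F^k$. We write $Y_K=Y\otimes_FK$. For a subspace $W\subseteq T$, its annihilator in $T^*$ is $W^\perp$.

\section{From groups to Grassmann complexes}\label{sec:realize}

In this section we list the properties that we need from a group, and show that they suffice.

\begin{definition}[Coset model]\label{def:model}
Let $G$ be a finite group with a subgroup $G_W$ for each subspace $W\subseteq T$, where $G_0=G$ and $G_A\subseteq G_W$ whenever $A\supseteq W$. Let $P_W$ be the operator on $L^2(G)$ that averages over the cosets $gG_W$. Let $V$ be a finite-dimensional representation of $G$ over $K$, and let $x\colon T\to V$ be $F$-linear. These data form an \emph{$(\eps,\Delta)$-coset model} if:
\begin{enumerate}
\item[(M1)] For $0\ne u\in T$, the stabilizer $\Stab(x(u))$ contains $G_{\ip u}$ and has order at most $\Delta$.
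\item[(M2)] If $W=A\cap B$ has codimension one in both $A$ and $B$, then $\|P_AP_B-P_W\|\le\eps$.
\item[(M3)] If $W\not\subseteq A$, then $[G_A:G_A\cap G_W]\ge1/\eps$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:realize}
Suppose that $[K:F]\ge k$. Every $(\eps,\Delta)$-coset model gives a $(k-1)$-dimensional Grassmann complex over $F$ that is a $\max(2\eps,1/|F|)$-two-sided link expander. It has at most $C$ faces through each point and at most $C|G|$ faces in total, where $C=C(k,|K|,\eps,\Delta)$. The span of its points maps linearly onto the $F$-span of $G\cdot x(T)$.
\end{proposition}

\begin{proof}
\textbf{Colors.} For each $W\ne0$, join two distinct cosets of $G_W$ if they contain elements $g,h$, respectively, with $g^{-1}h\in\Stab(x(u))$ for some $0\ne u\in T$. By (M1) this graph has degree at most $|T|\Delta^2$. Fix a proper coloring $\chi_W$ of it with $|T|\Delta^2+1$ colors.

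Let $\kappa_W\in W_K$ be a combination of a basis of $W$ whose coefficients are linearly independent over $F$. Applying the functionals in $A^\perp$ shows that, for every subspace $A\subseteq T$,
\begin{equation}\label{eq:kappa}
\kappa_W\in A_K\iff W\subseteq A.
\end{equation}

\textbf{The complex.} A \emph{block} is a pair $\beta=(W,a)$, where $W\ne0$ and $a$ is a color. It is \emph{active} for $g\in G$ if $\chi_W(gG_W)=a$. Fix $r\ge k$ with $|K|^{k-r}\le\eps$. Draw $g\in G$ uniformly. Then, independently for each block $\beta=(W,a)$, draw a $K$-linear map $\varphi_\beta\colon T_K\to K^r$. It is uniform among the maps with kernel exactly $K\kappa_W$ if $\beta$ is active, and uniform among the injective maps otherwise. Define the injective $F$-linear map
\[
\Phi(u)=\bigl(u,\ g\cdot x(u),\ (\varphi_\beta(u))_\beta\bigr),\qquad u\in T.
\]
The top faces of our complex are distributed as $\Phi(T)$. A random lower face is $\Phi(A)$, for a uniformly random subspace $A$ of the appropriate dimension.

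Write $\varphi^A=(\varphi_\beta|_{A_K})_\beta$. We use two facts.
\begin{enumerate}
\item[(a)] The face $\Phi(A)$ and the triple $(A,gG_A,\varphi^A)$ determine each other.
\item[(b)] The law of $\varphi^A$ given $g$ is a product over the blocks, and depends only on $gG_A$.
\end{enumerate}
For (a), the triple determines the face by (M1). Conversely, the face determines $A$ and $\Phi|_A$, and hence $\varphi^A$. Suppose that $A\ne0$. The block $(A,a)$ is active exactly when its map is not injective on $A_K$, so the face determines $\chi_A(gG_A)$. It also determines $g\cdot x(u)$ for some $0\ne u\in A$. By the choice of the coloring, these two determine $gG_A$.

For (b), the map $\varphi_\beta|_{A_K}$ is uniform among the maps with its kernel, by $\GL_r(K)$-invariance. By~\eqref{eq:kappa}, this kernel is nonzero exactly when $\beta=(W,a)$ is active and $W\subseteq A$. When $W\subseteq A$, the coset $gG_A$ determines $gG_W$.

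By (a), a point leaves at most $\Delta$ possibilities for $g$. There are boundedly many possibilities for $(\varphi_\beta)_\beta$. This gives both counting bounds. Projecting onto $V$ gives the statement about the span.

\textbf{Expansion.} Fix a face $\Phi(W)$ with $\dim W\le k-2$, and condition on it. A random edge of its link graph is $(\Phi(A),\Phi(B))$. Here $(A,B)$ is a uniformly random pair of distinct subspaces containing $W$ as a hyperplane, independent of $\Phi$.

\begin{claim}\label{clm:corr}
For every such pair, $\corr(\Phi(A),\Phi(B))\le2\eps$.
\end{claim}

Assume the claim, and split a mean-zero function on the link graph into its conditional mean given $A$ and a remainder. The walk preserves this orthogonal decomposition. On the first part it acts as the walk on a complete graph with at least $|F|+1$ vertices, so it has norm at most $1/|F|$. On the remainder it has norm at most $2\eps$.
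\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:corr}]
We keep the conditioning on $\Phi(W)$. By (a) and (b), $g$ is uniform on a coset of $G_W$. Given $g$, the blocks are still independent, and the law of $\varphi^A$ still depends only on $gG_A$.

Let $f$ and $h$ be mean-zero functions of $\Phi(A)$ and $\Phi(B)$. Write $f=f_0+f_1$ with $f_0=\E[f\mid gG_A]$, and write $h=h_0+h_1$ in the same way. Then $\E[f_1\mid g]=\E[h_1\mid g]=0$, so $\E fh=\E f_0h_0+\E f_1h_1$. By (M2), $|\E f_0h_0|\le\eps\|f_0\|\|h_0\|$. It remains to show that $|\E f_1h_1|\le2\eps\|f_1\|\|h_1\|$.

Call a block $(W',a)$ \emph{coupled} if it is active and $W'$ lies in $A+B$ but in neither $A$ nor $B$. Let $\mathcal C(g)$ be the set of coupled blocks. Write $A=W+\ip u$ and $B=W+\ip v$. For an uncoupled block $\beta$ there are two cases.
\begin{itemize}
\item The kernel of $\varphi_\beta$ meets $A_K\setminus W_K$ or $B_K\setminus W_K$. Then $\varphi_\beta(u)$ or $\varphi_\beta(v)$ is determined by $\varphi^W$.
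\item Otherwise $(\varphi_\beta(u),\varphi_\beta(v))$ is uniform among the pairs that are linearly independent modulo $\varphi_\beta(W_K)$. Its maximal correlation is that of an edge of the complete graph on the projective points of $K^r/\varphi_\beta(W_K)$.
\end{itemize}
In both cases $\corr(\varphi_\beta(u),\varphi_\beta(v))\le|K|^{k-r}\le\eps$, given $g$.

Given $g$, take the Efron--Stein decompositions $f_1=\sum_{I\ne\emptyset}f^{=I}$ and $h_1=\sum_{I\ne\emptyset}h^{=I}$, indexed by sets of blocks. They depend only on $gG_A$ and $gG_B$, respectively. Components with different index sets are uncorrelated. If $I$ contains an uncoupled block, then $f^{=I}$ and $h^{=I}$ have correlation at most $\eps$. Writing $\|\cdot\|_g$ for the conditional norm, we get
\[
|\E[f_1h_1\mid g]|\le\eps\|f_1\|_g\|h_1\|_g+\sum_{\emptyset\ne I\subseteq\mathcal C(g)}\|f^{=I}\|_g\|h^{=I}\|_g .
\]

Now fix a block $(W',a)$ with $W'\not\subseteq A$. The cosets of $G_{W'}$ that meet a given coset of $G_A$ have distinct colors, because $G_A\subseteq\Stab(x(u))$. By (M3), the block is therefore active with probability at most $\eps$ given $gG_A$. Thus $\Pr[I\subseteq\mathcal C(g)\mid gG_A]\le\eps$ for all $I\ne\emptyset$, and so
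\[
\E_g\sum_{\emptyset\ne I\subseteq\mathcal C(g)}\|f^{=I}\|_g^2\le\eps\|f_1\|^2 .
\]
The same holds for $h_1$. Cauchy--Schwarz completes the proof.
\end{proof}

\section{Mixing in unipotent groups}\label{sec:mixing}

In this section we prove the estimate behind (M2). Angle bounds for nilpotent groups were used in a similar way by Ershov and Jaikin-Zapirain~\cite{EJ} and in~\cite{KO}. The version below needs no information about commutators.

Let $Y$ be an $F$-vector space, possibly of infinite dimension. A \emph{one-parameter group} is a polynomial $\theta(s)$ with coefficients in $\operatorname{End}(Y)$ such that $\theta(0)=1$ and $\theta(s+s')=\theta(s)\theta(s')$. A family of one-parameter groups is \emph{jointly unipotent} if $Y\otimes\overline F$ has a finite filtration by invariant subspaces such that all the $\theta(s)$, $s\in\overline F$, act trivially on the successive quotients. This property passes to submodules, quotients, extensions, tensor products, exterior powers, and direct sums of copies of one module.

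\begin{lemma}[Mixing lemma]\label{lem:mixing}
Let $(\theta_i)_{i\in I\cup J}$ be a finite jointly unipotent family. Let $H_I$ be the group generated by the $\theta_i(s)$ with $i\in I$ and $s\in K$, and define $H_J$ and $H_{I\cup J}$ likewise. These groups are finite. In every unitary representation of $H_{I\cup J}$, the projections onto their invariant vectors satisfy
\[
\|P_IP_J-P_{I\cup J}\|\le C|K|^{-1/C},
\]
where $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
The nonconstant coefficients of the $\theta_i$ generate a nilpotent algebra $\mathcal A$. It is finitely generated, hence finite-dimensional, and so the groups are finite. Replace $\theta_i(s)$ by $\theta_i(zs)$ for a formal variable $z$. The new algebra is again finite-dimensional, and the new groups map onto the old ones under $z\mapsto1$. We may therefore assume that $\mathcal A$ is graded in degrees $1,\dots,e$, with the coefficient of $s^j$ in degree $j$. Each $\tau\in K^\times$ then acts on the groups by the automorphism that multiplies degree $j$ by $\tau^j$. It sends $\theta_i(s)$ to $\theta_i(\tau s)$.

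Over $\overline F$, the $\theta_i$ with $i\in I$ generate a connected algebraic group $\mathbf H_I$. Moreover, for some word $i_1\cdots i_t$ in $I$, the map
\[
(s_1,\dots,s_t)\mapsto\theta_{i_1}(s_1)\cdots\theta_{i_t}(s_t)
\]
is onto $\mathbf H_I$~\cite[Proposition 2.2]{Borel}. Call such a word \emph{full} for $I$. Any word in $I$ with a full subsequence is full. Fix a full word, and let $\nu$ be the law of the product for uniform $s\in K^t$. We show that
\begin{equation}\label{eq:word}
\|\pi(\nu)\|=O(|K|^{-1/2})\quad\text{for every nontrivial irreducible representation $\pi$ of $H_I$.}
\end{equation}

Let $a=\dim\mathbf H_I$. Outside a fixed hypersurface, every $s$ lies in a fiber of dimension $t-a$. An algebraic set of dimension $j$ and bounded degree has $O(|K|^j)$ points over $K$~\cite[Lemma 1]{LW}. We apply this to the hypersurface, to the fibers, and to $\mathbf H_I$. It gives $\nu=\nu_0+\nu_1$, where $\nu_1$ has mass $O(1/|K|)$ and $\nu_0\le O(|K|^{-a})\le O(1/|H_I|)$ pointwise. By Plancherel, $\sum_\pi\|\pi(\nu_0)\|^2=O(1)$.

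For all but at most $e^2$ values of $\tau$, we have $\tau^j\ne1$ for $1\le j\le e$. Such a $\tau$ fixes no nonidentity element of $H_I$, so the map $h\mapsto h^{-1}\tau(h)$ is a bijection. If $\tau(y)=g^{-1}yg$, write $g=h^{-1}\tau(h)$. Then $\tau$ fixes $hyh^{-1}$, and so $y=1$. Thus $\tau$ fixes only one conjugacy class. By Brauer's permutation lemma~\cite[Theorem 6.32]{Isaacs}, an automorphism fixes equally many classes and irreducible characters. Hence $\tau$ fixes no nontrivial irreducible representation.

It follows that $\pi$ has at least $(|K|-1)/e^2$ inequivalent twists $\pi\circ\tau$. One of them has $\|(\pi\circ\tau)(\nu_0)\|^2=O(1/|K|)$. Since $\nu$ is $\tau$-invariant, this proves~\eqref{eq:word}.

Choose full words $w_I$ and $w_J$ that use every letter of $I$ and of $J$. Some power $(w_Iw_J)^p$ is full for $I\cup J$. Applying~\eqref{eq:word} to these three words gives $\|(P_IP_J)^p-P_{I\cup J}\|=O(|K|^{-1/2})$. On the orthogonal complement of the $H_{I\cup J}$-invariant vectors, we conclude that
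\[
\|P_IP_J\|^{2p}=\|(P_IP_JP_I)^p\|\le\|(P_IP_J)^p\|=O(|K|^{-1/2}).\qedhere
\]
\end{proof}

\section{A small group with a large orbit span}\label{sec:group}

In this section we construct the coset model.

\begin{theorem}\label{thm:model}
Let $c\ge2$ be even, let $k=c+1$, and let $\eps>0$. For every sufficiently large extension $K$ of $F$ there is a $\Delta$ such that the following holds. For every $m\ge1$ there is an $(\eps,\Delta)$-coset model in which $|G|\le\exp(O(m^c))$ and $G\cdot x(T)$ contains $2^m$ linearly independent vectors.
\end{theorem}

\subsection{Exterior algebra}

Let $u_1,\dots,u_k$ be a basis of $T$, and put $\mathrm{vol}=u_1\wedge\dots\wedge u_k$. For a functional $\ell$, let $\hat\ell=\iota_\ell\mathrm{vol}\in\Lambda^cT$ be the contraction. It is linear in $\ell$, and for $\ell\ne0$ it is the wedge of a basis of $\ker\ell$. We have
\begin{equation}\label{eq:hinge}
u\wedge\hat\ell=\ell(u)\,\mathrm{vol}.
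\end{equation}
We use the same notation after extending scalars.

\begin{lemma}\label{lem:exterior}
Let $Y$ be a finite-dimensional space over $K$.
\begin{enumerate}
\item The images of the forms $\hat\ell$ under the maps $1+\phi$, for $\phi\in\Hom(T_K,Y)$, span $\Lambda^c(T_K\oplus Y)$.
\item There is a $\GL(Y)$-equivariant map $\exp\colon\Lambda^cY\to\Lambda Y$ such that $\exp(v+v')=\exp(v)\exp(v')$, and $\exp(v)=1+v$ for decomposable $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
The images in the first item include $\bigwedge_{i\in I}(u_i+\phi u_i)$ for all $|I|=c$. By inclusion--exclusion, their span contains every product obtained from $\bigwedge_{i\in I}u_i$ by replacing some factors with arbitrary vectors of $Y$. These products span $\Lambda^c(T_K\oplus Y)$.

For the second item, expand $v=\sum_Iv_Iy_I$ in basis monomials and put $\exp(v)=\prod_I(1+v_Iy_I)$. The monomials commute, since $c$ is even, and they square to zero. Over $\mathbb Q$ this formula equals $\sum_jv^j/j!$, which has all three properties. The properties are polynomial identities with integer coefficients, so they hold over $K$.
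\end{proof}

\subsection{The group}

Let $S$ be an $F$-vector space of dimension $c^2$. Define
\[
R=\Lambda(T\oplus S),\qquad L=\Lambda^c(T\oplus S)\subset R,\qquad b=\dim L .
\]
We write the product of $R$ by juxtaposition. The elements of $L$ are central in $R$. Fix $\beta_1,\dots,\beta_c\in\Lambda^cS$ whose product $\omega=\beta_1\cdots\beta_c$ is nonzero.

Next, form the exterior powers of the \emph{vector space} $L$, and identify $\Lambda^bL$ with $F=\Lambda^0L$. Let
\[
E=\bigoplus_{i\ge0}E_i,\qquad E_i\text{ a copy of }\Lambda^{i\bmod b}L,\qquad Z=T\oplus E .
\]
Let $e_0=1\in E_0$. For $\beta\in L$ and $0\le j<b$, define the operator $f_j(\beta)$ on $Z$ as follows. For $i\equiv j\pmod b$ it maps $E_i$ to $E_{i+1}$ by $\eta\mapsto\beta\wedge\eta$. It is zero on all the other summands.

The affine group $\Lambda^cZ\rtimes\GL(Z)$ acts faithfully on
\[
M=F\oplus Z\oplus\Lambda^cZ .
\]
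Translation by $v$ sends $1$ to $1+v$ and fixes the other two summands. For $\ell\in T_K^*$ we define four kinds of \emph{moves with label $\ell$}, acting on $R_K\oplus M_K$.
\begin{description}
\item[Rotations.] For $y$ in a fixed basis of $S$, take the map on $T\oplus S$ that fixes $S$ and sends $u\in T$ to $u+\ell(u)y$. It acts on $R$, on $L$, and on every $E_i$. It acts trivially on the summand $T$ of $Z$.
\item[Steps.] For $0\le j<b$, take the map $1+f_j(\hat\ell)$ on $Z$, where $\hat\ell$ is viewed in $L$.
\item[Shear.] Take the map on $Z$ that fixes $E$ and sends $u\in T$ to $u+\ell(u)e_0$.
\item[Translation.] Translate by $\hat\ell$, viewed in $\Lambda^cZ$.
\end{description}
Only rotations act nontrivially on $R$. A rotation $\rho$ is unipotent on $L$, so it respects the identification of $\Lambda^bL$ with $\Lambda^0L$. Therefore
\begin{equation}\label{eq:conj}
\rho f_j(\beta)\rho^{-1}=f_j(\rho\beta).
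\end{equation}

We now let the moves act on a finite-dimensional substitute for $M$. Choose a basis $(\alpha_a)$ of $L$, and let $\iota^a$ be the contractions with the dual basis. For $0\le j<b$, define the injective map
\[
\partial\colon\Lambda^{j+1}L\to L\otimes E_{b+j},\qquad\partial\eta=\sum_a\alpha_a\otimes\iota^a\eta .
\]
It does not depend on the basis, so it commutes with rotations. The Leibniz rule for $\iota^a(\beta\wedge\eta)$ gives
\begin{equation}\label{eq:koszul}
(1\otimes f_j(\beta))\,\partial\eta=\beta\otimes\eta-\partial(\beta\wedge\eta),\qquad\eta\in\Lambda^{j+1}L .
\end{equation}
On the right, $\beta\otimes\eta$ is read in $L\otimes E_{b+j+1}$, and the last term is zero for $j=b-1$. Put $Z_0=T\oplus E_0\oplus\dots\oplus E_{b-1}$ and
\[
\Psi=(L\otimes Z_0)\oplus\bigoplus_{j=0}^{b-1}\partial(\Lambda^{j+1}L)\ \subset\ L\otimes Z,\qquad\widetilde M=F\oplus\Psi\oplus\Lambda^c\Psi .
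\]
The moves act on $\widetilde M_K$ through $\Lambda^c\Psi\rtimes\GL(\Psi)$, as follows.
\begin{itemize}
\item Rotations and shears preserve $\Psi\subset L\otimes Z$, and act by restriction.
\item A step acts by $1+\tilde f_j(\hat\ell)$. The operator $\tilde f_j(\beta)$ equals $1\otimes f_j(\beta)$ on $L\otimes Z_0$. It sends $\partial\eta$ to $-\partial(\beta\wedge\eta)$ for $\eta\in\Lambda^{j+1}L$, and it is zero on the other summands. It preserves $\Psi$, because $L\otimes E_b=\partial(\Lambda^1L)$.
\item Translation by $v\in\Lambda^cT$ acts as translation by $\tilde v\in\Lambda^c\Psi$. Here $v\mapsto\tilde v$ is the linear map sending $u_{i_1}\wedge\dots\wedge u_{i_c}$, for $i_1<\dots<i_c$, to $(\beta_1\otimes u_{i_1})\wedge\dots\wedge(\beta_c\otimes u_{i_c})$.
\end{itemize}
By~\eqref{eq:koszul}, the two actions of a step differ only by a multiple of its label:
\begin{equation}\label{eq:error}
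(1\otimes f_j(\beta))\psi-\tilde f_j(\beta)\psi\in\beta\otimes Z\qquad\text{for all }\psi\in\Psi .
\end{equation}

Since $b\ge2$, we have $f_j(\beta)f_j(\beta')=0$ and $\tilde f_j(\beta)\tilde f_j(\beta')=0$. So each of the finitely many moves is a polynomial homomorphism $\ell\mapsto\theta(\ell)$, defined over $F$, from the additive group $T_K^*$.

Finally we truncate. The subspace $E_{\ge mb}$ is invariant. Let $E^{(m)},Z^{(m)},M^{(m)}$ be the spaces obtained by replacing $E$ with $E/E_{\ge mb}$. For $W\subseteq T$, let
\[
G_W=\bigl\langle\text{moves with labels in }(W^\perp)_K\bigr\rangle\ \subseteq\ \GL\bigl((R\oplus M^{(m)}\oplus\widetilde M)_K\bigr),\qquad G=G_0 .
\]
Since the moves are additive in their labels, $G_A$ and $G_B$ generate $G_{A\cap B}$. Set $\Delta=|\GL((R\oplus\widetilde M)_K)|$, which does not depend on $m$. As $\dim Z^{(m)}=O(m)$, we have
\[
|G|\le\Delta\cdot|K|^{O(m^2)+O(m^c)}=\exp(O(m^c)).
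\]

\subsection{The vectors and their stabilizers}

Define $\mu\colon\widetilde M\to R\otimes M^{(m)}$ by
\[
\mu(1)=\omega\otimes1,\qquad\mu(\psi)=\psi,\qquad\mu(\psi_1\wedge\dots\wedge\psi_c)=\psi_1\cdots\psi_c ,
\]
followed by truncation. The product is taken in the algebra $R^{\mathrm{even}}\otimes\Lambda Z$, in which every element of $L\otimes Z$ squares to zero. Thus $\mu$ is well defined, and $\mu(\tilde v)=\omega\otimes v$. Our representation and vectors are
\[
V=\Hom(\widetilde M,R\otimes M^{(m)})_K\oplus\Lambda Z^{(m)}_K,\qquad x(u)=(u\mu,\ u).
\]
Here $u\mu$ is $\mu$ followed by multiplication by $u\in R$. The group acts on the first summand of $V$ by conjugation. On the second summand, $\GL(Z^{(m)})$ acts naturally, and translation by $v$ multiplies by $\exp(v)$. This is an action by Lemma~\ref{lem:exterior}.

\begin{lemma}\label{lem:stab}
Properties \textup{(M1)} and, for $|K|\ge1/\eps$, \textup{(M3)} hold.
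\end{lemma}
\begin{proof}
Let $\ell(u)=0$. Rotations, steps and shears with label $\ell$ fix $u\in Z$. The translation sends $u$ to $(1+\hat\ell)\wedge u$, which equals $u$ by~\eqref{eq:hinge}.

Next consider $u\mu$. The map $\mu$ commutes with rotations, shears and translations. Those with label $\ell$ also commute with multiplication by $u\in R$. For a step, \eqref{eq:error} shows that its two actions on each $\psi\in\Psi$ agree modulo the ideal generated by $\hat\ell\otimes1$. The same then holds for products $\psi_1\cdots\psi_c$. Multiplication by $u$ kills this ideal, again by~\eqref{eq:hinge}. Hence $G_{\ip u}$ fixes $x(u)$.

Now let $u\ne0$, and suppose that $g\in\Stab(x(u))$ acts trivially on $R\oplus\widetilde M$. Then $g$ fixes the image of $u\mu$ pointwise. This image contains $u\omega\otimes1$ and $u\beta_1\otimes Z_0$, and $u\omega\ne0$. So $g$ has no translation part, and it fixes $Z_0$. Every move preserves $E^{(m)}$ and commutes there with the shift $E_i\to E_{i+b}$. Thus $g$ fixes all of $Z^{(m)}$, and $g=1$. It follows that $|\Stab(x(u))|\le\Delta$.

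For (M3), choose $w\in W$ and $\ell\in A^\perp$ with $\ell(w)\ne0$. The group $G_W$ fixes $w\in Z$. The shears with labels in $K\ell$ lie in $G_A$, and they send $w$ to $|K|$ different vectors.
\end{proof}

\begin{lemma}\label{lem:span}
For $u\ne0$, the orbit of $x(u)$ contains $2^m$ linearly independent vectors.
\end{lemma}
\begin{proof}
We work with the image of $G$ in the affine group of $Z_K^{(m)}$. Let $G'$ be generated by the rotations and steps, and let $E'$ be the $K$-span of $G'e_0$. The rotations generate all maps $1+\phi$ with $\phi\in\Hom(T_K,S_K)$. By~\eqref{eq:conj} and Lemma~\ref{lem:exterior}, $E'$ is invariant under $f_j(\beta)$ for all $j$ and all $\beta\in L$. Hence $E'=E^{(m)}_K$.

Conjugating a shear by $g\in G'$ gives the map $w\mapsto w+\ell(w)ge_0$. So the group contains all maps $1+\phi$ with $\phi\in\Hom(T_K,E_K^{(m)})$. Conjugating the translations by these maps, and using Lemma~\ref{lem:exterior} again, we find that it contains every translation.

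We have $\dim E^{(m)}=m(2^b-1)\ge mc$. Choose monomials $v_1,\dots,v_m\in\Lambda^cE^{(m)}$ in disjoint sets of basis vectors. The orbit of $u\in\Lambda Z^{(m)}$ contains $u\wedge\prod_{i\in I}(1+v_i)$ for every $I\subseteq[m]$. These $2^m$ vectors have distinct top-degree monomials, so they are linearly independent.
\end{proof}

\subsection{Expansion}

\begin{lemma}\label{lem:unipotent}
Let $0\ne u\in T$. The one-parameter groups $s\mapsto\theta(s\ell)$, where $\theta$ is a move and $\ell\in u^\perp$, are jointly unipotent on the untruncated space $R\oplus M\oplus\widetilde M$.
\end{lemma}
\begin{proof}
The rotations are jointly unipotent on $T\oplus S$, and hence on $R$, $Z$ and $\Psi$. The other moves act trivially on $R$. The spaces $\Psi\cap(L\otimes E_{\ge i})$ give a finite invariant filtration of $\Psi$, and only rotations act nontrivially on its quotients. This handles $R$ and $\Psi$.

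For $Z$, let $L_u=u\,\Lambda^{c-1}(T\oplus S)$. This is a proper subspace of $L$. For $\ell\in u^\perp$, it contains $\hat\ell$ and is preserved by the rotations with label $s\ell$. Let $E^{[a]}$ be spanned by the images of $E$ under all products of $a$ operators $f_j(\beta)$ with $\beta\in L_u$. By~\eqref{eq:conj}, the filtration
\[
Z\supset E=E^{[0]}\supset E^{[1]}\supset\cdots
\]
is invariant, and only rotations act nontrivially on its quotients. A nonzero product of $2b$ such operators would pass through a whole period from $\Lambda^0L$ to $\Lambda^bL$. There it would multiply by the wedge of $b$ vectors of $L_u$, which is zero. Thus $E^{[2b]}=0$, which handles $Z$.

The property passes to $\Lambda^cZ$ and $\Lambda^c\Psi$, and then to the extensions $M$ and $\widetilde M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Only (M2) remains. Let $\eta=\eps/(1+\eps)$. If $A\cap B\ne0$, then Lemma~\ref{lem:unipotent} applies to the moves with labels in $A^\perp\cup B^\perp$. The truncated groups are quotients of the untruncated ones. So Lemma~\ref{lem:mixing} gives, for all large $K$ and uniformly in $m$,
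\begin{equation}\label{eq:local}
\|P_AP_B-P_{A\cap B}\|\le\eta\qquad\text{whenever }A\cap B\ne0 .
\end{equation}

The remaining case is that of two distinct one-dimensional subspaces $A_1,A_2$. We use the trickling-down argument of~\cite{Opp}. Write $T=A_1\oplus A_2\oplus A_3$, where $A_3\ne0$ because $k\ge3$. Let $\lambda=\max_{i\ne j}\|P_{A_i}P_{A_j}-P_0\|$. Any two of the groups $G_{A_i}$ generate $G$, so $\lambda<1$.

Suppose that $\lambda>0$. Choose unit vectors $f,h$ of mean zero, invariant under $G_{A_i}$ and $G_{A_j}$ respectively, with $\ip{f,h}=\lambda$. Let $l$ be the third index, and put $\alpha=\|P_{A_l}f\|\le\lambda$ and $\alpha'=\|P_{A_l}h\|\le\lambda$. Applying~\eqref{eq:local} to $A_i+A_l$ and $A_j+A_l$ gives
\[
\lambda\le\alpha\alpha'+\eta\sqrt{(1-\alpha^2)(1-\alpha'^2)}\le\alpha\alpha'+\eta(1-\alpha\alpha')\le\eta+(1-\eta)\lambda^2 .
\]
Since $\lambda<1$, it follows that $\lambda\le\eta/(1-\eta)=\eps$.
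\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ be the even member of $\{d,d+1\}$. Let $F$ be an extension of $\F_q$ with $|F|\ge1/\gamma$, and put $\eps=\gamma/2$ and $m=\lceil\log_2n\rceil$. Apply Theorem~\ref{thm:model} and Proposition~\ref{prop:realize} with a fixed large $K$. We obtain a $c$-dimensional $\gamma$-two-sided link expander $X'$ over $F$. It has bounded degree and $\exp(O(m^c))$ faces, and its span has dimension at least $2^m\ge n$.

\textbf{Changing the field.} Let $(x_0,\dots,x_d)$ be the first $d+1$ vectors of a random frame of $X'$. Let $X$ be the complex whose random top face is their $\F_q$-span. The law of this tuple is invariant under $\GL_{d+1}(\F_q)$, so it is a random frame of $X$. By Lemma~\ref{lem:frames}, $X$ is a $\gamma$-two-sided link expander. The degree and the size have grown by at most a constant factor. The points of $X$ span the same space as those of $X'$, and it has dimension $n'\ge n$ over $\F_q$.

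\textbf{Fixing the dimension.} Let $\Omega$ be the union of all the faces of $X$, as a set of vectors. For large $n$ we have $|\Omega|^2<q^n$. If $n'>n$, choose a vector $v\notin\Omega-\Omega$ in the span of $\Omega$. The set $\Omega-\Omega$ is closed under scalars, so the quotient by $\ip v$ is injective on $\Omega$. It therefore maps $X$ isomorphically onto a complex that spans $n'-1$ dimensions. Repeat this until the dimension is $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cayley}]
We follow~\cite{Gol}. Assume that $\gamma<1$, and take $X$ from Theorem~\ref{thm:main} with $q=2$, $d=D-1$ and parameter $\gamma/2$. A random top simplex is $\{v,v+x_0,\dots,v+x_d\}$, for uniform $v\in\F_2^n$ and a random frame of $X$. The differences from any one of its vertices again form a random frame. So the link of each vertex is the complex of unordered frames of $X$, and the counting bounds follow.

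By Lemma~\ref{lem:frames}, the links of all nonempty faces are $\gamma/2$-two-sided expanders. The underlying graph is connected, because $X$ spans $\F_2^n$. By the trickling-down theorem~\cite{Opp}, a connected complex whose vertex links are $\lambda$-two-sided expanders has a $\frac{\lambda}{1-\lambda}$-two-sided expander as its underlying graph. For $\lambda=\gamma/2$ this is at most $\gamma$.
\end{proof}

\section{Linearity testing on Grassmann complexes}\label{sec:blr}

In this section we prove Theorem~\ref{thm:blr}. Put $\gamma=\frac1{200}$, and let $(x,y,u,v)$ be the first four vectors of a random frame. Their law is invariant under $\GL_4(\F_2)$.

We need two facts about maximal correlation. First, splitting a function of $(B_1,B_2)$ into its conditional mean given $B_1$ and a remainder shows that
\[
\corr(A,(B_1,B_2))\le\corr(A,B_1)+\max_{B_1}\corr(A,B_2\mid B_1).
\]
With Lemma~\ref{lem:frames}, this gives $\corr(x,(u,v))\le2\gamma$ and $\corr((x,y),(u,v))\le4\gamma$. Second, if an event $\mathcal E$ of probability $p$ is determined by $B$, then
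\begin{equation}\label{eq:sampler}
\E\bigl[\Pr[\mathcal E\mid A]^2\bigr]\le p^2+\corr(A,B)^2\,p .
\end{equation}

\begin{claim}\label{clm:step}
If $f$ fails the test with probability $\eps$, then some $f'$ with $\Pr[f'\ne f]\le2\eps$ fails it with probability at most $6000(\eps+\gamma^2)\eps$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:blr}]
We may assume that $\eps\le\gamma^2$, since otherwise $g=0$ works. Each application of the claim then at least halves the failure probability. As $X$ is finite, this probability reaches zero after finitely many applications. The total distance traveled is at most $4\eps$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:step}]
Write $\delta(x,y)=f(x)+f(y)+f(x+y)$. Let $a(x)$ be a most likely value of $\delta(x,u)$ given $x$, and set $f'=f+a$. By Markov's inequality, $\Pr[a(x)=1]\le2\eps$.

Call $(x,u)$ \emph{bad} if $\delta(x,u)\ne a(x)$. Let $b_x\le\frac12$ be the probability of this given $x$, and let $\eps_x=\Pr[\delta(u,v)=1\mid x]$. We have $\delta(x,u)+\delta(x,v)=\delta(u,v)+\delta(x+u,x+v)$. By the expansion of the link of $x$,
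\[
2(1-\gamma)b_x(1-b_x)\le\Pr[\delta(x,u)\ne\delta(x,v)\mid x]\le2\eps_x ,
\]
so $b_x\le4\eps_x$. Hence $\E b_x\le4\eps$, and $\E b_x^2\le16(\eps^2+4\gamma^2\eps)$ by~\eqref{eq:sampler}.

Now consider the identity
\[
\delta(x,y)+\delta(x,u)+\delta(y,v)+\delta(x+y,u+v)=\delta(u,v)+\delta(x+u,y+v).
\]
Suppose that $f'$ fails on $(x,y)$. Then for every $(u,v)$ one of five events occurs: one of the pairs $(x,u)$, $(y,v)$, $(x+y,u+v)$ is bad, or one of the two terms on the right equals $1$. So one of these events has probability at least $\frac15$ given $(x,y)$.

By~\eqref{eq:sampler} and symmetry, the second moment of this conditional probability is at most $\E[b_x^2+\gamma^2b_x]$ for each of the first three events. It is at most $\eps^2+16\gamma^2\eps$ for each of the last two. Therefore $f'$ fails with probability at most
\[
25\bigl(3(16\eps^2+68\gamma^2\eps)+2(\eps^2+16\gamma^2\eps)\bigr)\le6000(\eps+\gamma^2)\eps .\qedhere
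\]
\end{proof}

\end{document}
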